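\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pt}{\partial}
\newcommand{\w}{\omega}
\newcommand{\jk}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\BS}{BS}

\begin{document}

\title{The inviscid limit of Navier-Stokes equations for axisymmetric vortex-wave data in three dimensions}
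\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the inviscid limit of the Navier-Stokes equations on $\RR^2\times\TT$ for axisymmetric data made of a straight vortex filament of fixed circulation and a smooth vorticity, possibly with swirl, supported away from the filament. The limit is a three-dimensional vortex-wave system, and it is attained on a time interval independent of the viscosity $\nu$, at the optimal rate $\sqrt{\nu\log(1/\nu)}$. Although the ambient flow exerts an axial strain of order one, the filament is not stretched. Its core remains the planar Lamb-Oseen vortex, shielded by a column of fluid that does not follow the ambient axial velocity. The local stretching law of Burgers and Lundgren is thus false for such filaments. We show that it is true for weak ones, and that the transition occurs at circulations $\nu^{1/2+o(1)}$.
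\end{abstract}

\section{Introduction}

This paper concerns the behavior as $\nu\to0$ of solutions to the incompressible Navier-Stokes equations
\begin{equation}\label{NS}
\pt_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=\nu\Delta u^\nu,\qquad \nabla\cdot u^\nu=0,
\end{equation}
on $\RR^2\times\TT$, $\TT=\RR/2\pi\mathbb Z$, when the initial vorticity is the sum of a line vortex and a regular part.

In the plane, Gallay \cite{Ga} derived the Helmholtz-Kirchhoff system from data consisting of point vortices. Nguyen and Nguyen \cite{NN} added a regular background and obtained, for short times, the vortex-wave system of Marchioro and Pulvirenti \cite{MP}. The restriction on time was recently removed in \cite{Ng}; see also \cite{DG} for a vortex in a prescribed flow. In all these works the core of a vortex is, to leading order, a Lamb-Oseen vortex of radius $\sqrt{\nu t}$ carried by the ambient flow.

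In three dimensions the point vortex becomes a filament, and the ambient flow can stretch it. At fixed viscosity, solutions with filament data were constructed in \cite{GiM} for small circulation and in \cite{BGH} for any circulation. Their motion is described in \cite{FV} when the circulation is small compared with $\nu$; see also \cite{FIV}. The inviscid limit at fixed circulation was established by Gallay and \v Sver\'ak \cite{GS} for a circular filament. That flow has no swirl, so the stretching of a vortex line is determined by its distance to the axis. The standard picture of stretching comes instead from the solutions of Burgers \cite{Bu} and Lundgren \cite{Lu}, in which a uniform axial strain makes the core thinner; see \cite{GaM} for their stability.

The strain produced by an actual distribution of vorticity is not uniform along the filament, and there are two competing predictions for its effect. One may apply Lundgren's solution in each cross section, with the local rate of strain. On the other hand, Moore and Saffman \cite{MS} argued that fast axial waves keep the core radius uniform along the filament. These waves are modeled in \cite{LA}, and their effect is seen in the simulations \cite{VJO,AADN}, the second of which concerns a vortex surrounded by a periodic array of vortex rings. We are not aware of a rigorous result on this question. We answer it for axisymmetric flows.

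\subsection{Vortex-wave system}

In cylindrical coordinates $(r,\theta,z)$, we consider the data
\begin{equation}\label{data}
u^\nu_{|t=0}=\frac\alpha r\,e_\theta+v_0 .
\end{equation}
The first term is a filament of circulation $2\pi\alpha$ on the axis. We take $0<\alpha\le1$; any other fixed nonzero circulation is reduced to $\alpha=1$ by a reflection and a change of time unit. Throughout, $v_0\in H^\infty(\RR^2\times\TT)$ is axisymmetric and divergence-free, and $\curl v_0$ has compact support disjoint from the axis. No smallness or analyticity is assumed, and $v_0$ may have swirl.

By symmetry the filament stays on the axis. The regular vorticity should be transported and stretched by the full velocity, which gives the vortex-wave system
\begin{equation}\label{VW}
\pt_tv+v\cdot\nabla v+(\curl v)\times\frac\alpha r\,e_\theta+\nabla p=0,\qquad\nabla\cdot v=0,\qquad v_{|t=0}=v_0 .
\end{equation}
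After $e_\theta/r$ is cut off near the axis, the Sobolev theory of the Euler equations applies to \eqref{VW}. Hence there are $T_0,d>0$ and a unique smooth solution on $[0,T_0]$, with all Sobolev norms bounded uniformly in $\alpha$, such that $\curl v$ is supported in $\{r\ge45d\}$. We set
\[
U(t,z)=v_z(t,r=0,z),\qquad \bar U(t)=\frac1{2\pi}\int_\TT U\,dz .
\]
Thus $\pt_zU$ is the ambient rate of stretching along the filament.

When $v_0=0$, the solution of \eqref{NS}, \eqref{data} is the Lamb-Oseen vortex
\[
\bar u=\frac\alpha r(1-e^{-y})\,e_\theta,\qquad \curl\bar u=\bar\w\,e_z,\qquad \bar\w=\frac{\alpha}{2\nu t}e^{-y},\qquad y=\frac{r^2}{4\nu t}.
\]
The local stretching law predicts instead that $ru^\nu_\theta$ is close to
\begin{equation}\label{local}
\Gamma^*=\alpha\big(1-e^{-r^2/4\nu s(t,z)}\big),\qquad\text{where}\quad \pt_ts+\pt_z(Us)=1,\quad s_{|t=0}=0 .
\end{equation}
Since $s=t-\frac12t^2\pt_zU+O(t^3)$, the two profiles differ by a relative amount independent of $\nu$.

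\subsection{Main result}

By a \emph{strong solution} on $[0,T]$ we mean an axisymmetric solution of \eqref{NS} with
\[
u^\nu-\bar u\in C([0,T];L^2)\cap L^2(0,T;H^1)\cap L^4(0,T;L^\infty_zL^4(\RR^2)).
\]
This is a Serrin-type class, and \eqref{data} means that $u^\nu-\bar u=v_0$ at $t=0$. Define $Y(t)>0$ and a radius $R(t)$ by
\begin{equation}\label{defY}
Y^4e^Y=\frac{\alpha^2t}{4\nu},\qquad R=\sqrt{4\nu tY}.
\end{equation}
For fixed $\alpha$ and $t>0$, we have $Y\sim\log(1/\nu)$.

\begin{theorem}\label{main}
Let $v_0$ be as above and $0<\kappa\le\frac12$. There are $T,\nu_0,C>0$ such that, for $\nu\le\nu_0$ and $\nu^{1/2-\kappa}\le\alpha\le1$, the problem \eqref{NS}, \eqref{data} has a unique strong solution on $[0,T]$. It is smooth for $t>0$ and satisfies
\begin{align}
\sup_{0<t\le T}\ \sup_{z}\ \big\|u^\nu-\bar u-v+(U-\bar U)\mathbf 1_{\{r\le R(t)\}}e_z\big\|_{L^2(\RR^2)}&\le C\sqrt\nu,\label{main1}\\
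\int_0^T\sup_z\big\|e_z\cdot\curl u^\nu-\bar\w\big\|^2_{L^1(r\le d)}\,\frac{dt}t&\le C\nu .\label{main2}
\end{align}
\end{theorem}

The theorem includes every fixed circulation, and it has three consequences.
\begin{itemize}
\item The vortex-wave system \eqref{VW} is the inviscid limit, with the exact rate
\[
\|u^\nu-\bar u-v\|_{L^2(\RR^2)}=\sqrt{4\pi\nu tY}\,|U-\bar U|+O(\sqrt\nu).
\]
\item The core is not stretched. The swirl is within $O(\sqrt\nu)$ of $\bar u$ near the axis, whereas the profile \eqref{local} is at a distance of order $\alpha|s/t-1|$ from $\bar u$. That distance is much larger than $\sqrt\nu$ wherever $s\ne t$.
\item On the disc $r\le R(t)$, the root mean square of $u^\nu_z-\bar U$ is $O((tY)^{-1/2})$. The fluid there moves with the mean axial velocity, as in a Taylor column. Unless $U$ is constant in $z$, $u^\nu-\bar u$ does not converge to $v$ in $L^\infty$.
\end{itemize}
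The exponent $\frac12$ is sharp: below it, the local law holds.

\begin{theorem}\label{weak}
Let $v_0$ be as above and $0<\kappa\le\frac12$. There are $T,\nu_0,C>0$ such that, for $\nu\le\nu_0$ and $\nu\le\alpha\le\nu^{1/2+\kappa}$, the problem \eqref{NS}, \eqref{data} has a unique strong solution on $[0,T]$, and
\[
\sup_{0<t\le T}\sup_z\|u^\nu-\bar u-v\|_{L^2(\RR^2)}\le C\sqrt\nu,\qquad \sup_{0<t\le T}\ \sup_{r\le d,\,z}|ru_\theta^\nu-\Gamma^*|\le C\nu^\kappa\alpha .
\]
\end{theorem}

The criterion is therefore not the Reynolds number $\alpha/\nu$. It is the ratio of the swirl velocity $\alpha/\sqrt{\nu t}$, which is also the speed of the axial waves, to the ambient velocity. As in \cite{NN}, the time $T$ is independent of $\nu$ but may be small. We do not treat long times, non-axisymmetric perturbations, or the transition $\alpha\approx\sqrt\nu$.

We now describe the proof. The linearization at $\bar u$ contains a wave operator of size $\alpha/\nu t$. It is skew-symmetric for Rayleigh's energy \cite{Ra}, whose weight here is $(e^y-1)/y$. The ambient strain forces these waves at order one, so $\bar u+v$ is not an approximate solution. The restoring force decays like $e^{-y}$, and it balances viscosity at $y=Y$. There the axial velocity passes from $\bar U$ to $U$ across a thin shear layer. We construct this layer from an explicit solution of a sixth-order equation, similar to Onsager's equation for the gas centrifuge \cite{WM}.

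The shear in the layer is of size $\nu^{-1/2}$, and it costs one $z$-derivative in the energy estimate. Since the background vorticity is away from the axis, the ambient flow is analytic near it, an observation that goes back to Maekawa \cite{Mae} for boundary layers. We may thus use a decreasing radius of analyticity, in the manner of \cite{Ch,CGP}. A direct estimate, however, consumes this radius at the rate $\sqrt Y$, and gives a time of existence that tends to zero. The key step is Lemma \ref{lem-linear}, a smoothing estimate for the flux through the layer, which removes this factor. Its multiplier uses a cylindrical version of Ukai's combination of velocity components \cite{Uk}.

\subsection{Notations}

We drop the superscript $\nu$ and write $b=u_re_r+u_ze_z$ for the meridional velocity, $a=u_\theta-\bar u_\theta$, and $\w=\pt_zu_r-\pt_ru_z$. Set
\[
\Omega=\frac{\bar u_\theta}r,\qquad \rho=\frac{2\Omega}{\bar\w}=\frac{e^y-1}y,\qquad N=\sqrt\rho\,\bar\w=\frac{2\Omega}{\sqrt\rho}.
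\]
With $\Delta_1=\Delta-r^{-2}$ and $T_X^\pm g=X\cdot\nabla g\pm X_rg/r$, the equations \eqref{NS} become
\begin{equation}\label{scalar}
(\pt_t+T_b^+-\nu\Delta_1)a=-\bar\w b_r,\qquad(\pt_t+T_b^--\nu\Delta_1)\w=\pt_z\big(2\Omega a+a^2/r\big).
\end{equation}
We denote by $\PP$ the Leray projector, by $\Delta_h$ the Laplacian of $\RR^2$, and by $\BS(g)$ the divergence-free meridional field in $L^2$ with curl $ge_\theta$. A prime stands for $\pt_y$. The Fourier coefficients of $g$ in $z$ are $g_k$, and $\|\cdot\|$ is the norm of $L^2(\RR^2)$, so that $\|g_k\|^2=4\pi\nu t\int|g_k|^2dy$. Put
\[
L=\log\frac1\nu,\qquad\sigma=\frac d2,\qquad[k]=\min\Big(|k|,\frac1\nu\Big),\qquad\|g\|_\lambda^2=\sum_k\jk k^4e^{2\lambda[k]}\|g_k\|^2 .
\]
For a function $\phi\ge0$ independent of $z$, we write
\[
g=\cO(\phi)\qquad\text{if}\quad|g_k|\le C_j\jk k^{-j}e^{-\sigma[k]}\phi\quad\text{for all }j .
\]
Since $[k]$ is subadditive, this notation is compatible with products and with $\pt_z$. Constants depend only on $v_0$ and $\kappa$, and $\nu$ and $T\le\min(1,d,T_0)$ are small.

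For $r<45d$ the field $v$ has no swirl and $v_z=\sum U_kI_0(kr)e^{ikz}$. Hence $\pt_t^iU=\cO(1)$ for all $i$, and on $r\le22d$,
\begin{equation}\label{vh}
\nabla v=\cO(1),\qquad v=v^h+\cO(r^2)e_z+\cO(r^3)e_r,\qquad v^h:=Ue_z-\frac r2\pt_zU\,e_r .
\end{equation}

\section{Approximate solution}\label{sec-app}

In this section $\nu^{1/2-\kappa}\le\alpha\le1$ and $t_0\le t\le T$, where $t_0=\nu^{(1+\kappa)/2}/\alpha$. From \eqref{defY},
\begin{equation}\label{Ybounds}
\nu^{3/4}\le t_0\le\nu^{3\kappa/2},\qquad\frac\kappa4L\le Y\le L,\qquad e^{-Y/2}=\frac{2Y^2\sqrt\nu}{\alpha\sqrt t}\le2L^2\nu^{\kappa/4},
\end{equation}
and $(t\pt_t)^iY$ is bounded for $i\ge1$. We use the layer variable $\eta=y-Y$ and write $\fe=e^{-|\eta|/8}$, so that $\|\fe\|\lesssim\sqrt{\nu t}$.

\subsection{Construction of the layer}

\begin{lemma}\label{lem-F}
There is a real solution $\Phi$ of $\pt_\eta^4(\pt_\eta+1)^2\Phi=e^{-\eta}\Phi$ on $\RR$ such that, for all $j,n\ge0$ and $\vartheta<1$,
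\[
|\pt_\eta^j\Phi|\le Ce^{n\eta}\quad(\eta\le0),\qquad|\pt^j_\eta(\Phi'-1)|\le Ce^{-\vartheta\eta}\quad(\eta\ge0).
\]
\end{lemma}

\begin{proof}
Writing $s!$ for the gamma function at $1+s$, set
\[
\Phi(\eta)=\frac1{2\pi i}\int_{\operatorname{Re}s=1}\mathfrak g(s)e^{s\eta}ds,\qquad\mathfrak g(s)=\frac{(s!)^4}{s^2\,((-s)!)^2}.
\]
By Stirling's formula, $\mathfrak g$ decays like $e^{-\pi|\operatorname{Im}s|}$ in vertical strips, up to powers of $s$. Its only pole in $\operatorname{Re}s>-1$ is at $0$, where $\mathfrak g\sim s^{-2}$. The relation $\mathfrak g(s+1)=s^4(s+1)^2\mathfrak g(s)$ gives the equation. Moving the contour to $\operatorname{Re}s=n+1$ gives the first bound. Moving it to $\operatorname{Re}s=-\vartheta$ produces the residue $\eta+\text{const}$, and gives the second.
\end{proof}

Define an axial velocity $W$ and the corresponding divergence-free field $B^h$ by
\begin{equation}\label{defm}
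\begin{gathered}
m=\sum_{k\ne0}U_k\big(\Phi'(\eta-2\log|k|)-1\big)e^{ikz},\qquad W=U+m,\\
V=-\int_0^y\pt_zW\,dy,\qquad B^h=\frac{2\nu t}rV\,e_r+W e_z .
\end{gathered}
\end{equation}
Thus $B^h\cdot\nabla=V\pt_y+W\pt_z$, and $W$ is close to $\bar U$ below the layer and to $U$ above it. By Lemma \ref{lem-F},
\begin{equation}\label{Bh}
m+(U-\bar U)\mathbf 1_{\eta\le0}=\cO(\fe),\qquad B_r^h=\cO(r),\qquad B^h_r=\cO\big(\sqrt{\nu t/Y}\,(1+\eta_+)\big).
\end{equation}
The swirl is chosen so that its centrifugal pressure drives this axial flow. With $\pt_t$ taken at fixed $r$, let
\[
G=(\pt_t-\nu\Delta_h)m+Vm'+W\pt_zW-U\pt_zU .
\]
The mean of $G$ in $z$ is zero. Indeed $m_0=0$, and $V_k\overline{m_k'}$ equals $ik|U_k|^2$ times a real function even in $k$, so the modes $\pm k$ cancel in the mean of $Vm'$. We may therefore set
\begin{equation}\label{layer}
P=-\pt_z^{-1}G,\qquad a^\ell=\frac{\pt_rP}{2\Omega},\qquad\w^\ell=-\pt_rm=-\frac r{2\nu t}m',\qquad b^\ell=\PP(me_z)=\BS(\w^\ell).
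\end{equation}

\subsection{Estimating the error term}

Let $\cP$ be the class of functions $p(t,\eta,z)$, defined for $\eta\ge-Y$, such that
\[
(t\pt_t)^i\pt_\eta^jp=\cO\big(\min(e^{n\eta},e^{-\vartheta\eta})\big)\qquad\text{for all }i,j,n\ge0,\ \vartheta<1 .
\]
It contains $m'$. It is stable under $t\pt_t$, $\pt_\eta$, $\pt_z^{\pm1}$ and multiplication by $\eta$, $U$, $m$ or $V$.

\begin{proposition}\label{prop-app}
There holds
\begin{equation}\label{app1}
\PP\big\{(\pt_t-\nu\Delta_h)m\,e_z+\w^\ell e_\theta\times B^h-2\Omega a^\ell e_r\big\}=0 .
\end{equation}
There are $\gamma,\hat\gamma\in\cP$, vanishing on the axis, such that
\begin{equation}\label{app2}
a^\ell=\frac{4\nu Y^3}{\alpha r}\gamma,\qquad\mathcal R:=\Big(\pt_t+T^+_{B^h}-\nu\Delta_h+\frac\nu{r^2}\Big)a^\ell+\bar\w B_r^h=\frac{4\nu Y^3}{\alpha tr}\hat\gamma .
\end{equation}
Finally,
\begin{equation}\label{app3}
b^\ell=B^h-v^h+\cO(\nu L^2)e_z+\cO(\nu L^2r)e_r,\qquad\|b^\ell-me_z\|_\sigma\lesssim\nu L^2 .
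\end{equation}
\end{proposition}

\begin{proof}
We have $\w^\ell e_\theta\times B^h=Vm'e_z-\frac12\pt_r(W^2-U^2)e_r$. Modulo gradients, $\pt_rg\,e_r$ equals $-\pt_zg\,e_z$. The bracket in \eqref{app1} is therefore equivalent to $(G+\pt_zP)e_z=0$.

For \eqref{app2} we use
\[
\pt_t|_r=\pt_t|_\eta-\Big(\frac yt+\dot Y\Big)\pt_y,\qquad\nu\Delta_h=\frac1t(y\pt_y^2+\pt_y),\qquad\nu\Big(\pt_r^2-\frac1r\pt_r\Big)=\frac yt\pt_y^2 .
\]
Since $y=Y+\eta$, these give $tG'+Y(m'''+m'')\in\cP$. Next, $ra^\ell=\frac{4\nu t}\alpha\frac{y^2}{1-e^{-y}}P'$, and $\frac{y^2}{1-e^{-y}}-y^2$ is bounded together with its derivatives. Hence $\gamma$ vanishes on the axis, and
\[
\gamma-\gamma^0\in Y^{-1}\cP,\qquad\gamma^0=\pt_z^{-1}(m'''+m'').
\]
By \eqref{defY}, $\frac{\alpha^2t}{4\nu Y^3}e^{-y}=Ye^{-\eta}$. Computing $r\mathcal R$ with the same formulas, we find
\[
\hat\gamma-Y\big(e^{-\eta}V-(\pt_\eta^2+\pt_\eta)\gamma^0\big)\in\cP .
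\]
The equation for $\Phi$ gives $(\pt_\eta^2+\pt_\eta)\gamma^0_k=-ikU_ke^{-\eta}\Phi(\eta-2\log|k|)$, whereas
\[
V_k=-ikU_k\big(\Phi(\eta-2\log|k|)-\Phi(-Y-2\log|k|)\big).
\]
The main terms cancel, and $ikU_kYe^{-\eta}\Phi(-Y-2\log|k|)$ is left. This defines an element of $\cP$, since $\Phi(-Y-2\log|k|)=O(e^{-nY})$ for all $n$ and $\eta\ge-Y$. So $\hat\gamma\in\cP$. It vanishes on the axis because $\gamma$ and $V$ do.

Finally $b^\ell=me_z-\nabla\varphi$, where $\varphi_0=0$ and $\varphi_k=-\frac{ik}{2\pi}K_0(|k||\cdot|)\star m_k$. The function $m$ is $\cO(\mathbf 1_{\eta\le0}+\fe)$, and this majorant has $L^1$ norm $O(\nu L)$. Since $K_0$ has a logarithmic singularity, $\varphi=\cO(\nu L^2)$. This gives the axial component in \eqref{app3}, and the radial one follows by incompressibility. The last bound follows from $\|(\nabla\varphi)_k\|^2\le|k|\|m_k\|_{L^1}\|\varphi_k\|_{L^\infty}$.
\end{proof}

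We will measure the swirl with the weight $\sqrt\rho$, and the vorticity with the weight
\[
J=\mu\sqrt y\,e^{y/2},\qquad\mu=\frac{\nu t}{\max(\alpha,\sqrt\nu)} .
\]
By \eqref{Ybounds},
\[
\frac{\sqrt\rho}r\,\frac{4\nu Y^3}\alpha=\frac Yy\sqrt{1-e^{-y}}\;e^{\eta/2},\qquad J\,\frac r{2\nu t}=\frac{ty}{2Y^2}\,e^{\eta/2}.
\]
Therefore Proposition \ref{prop-app} yields
\begin{equation}\label{sizes}
\sqrt\rho\,a^\ell,\ J\w^\ell,\ t\sqrt\rho\,\mathcal R=\cO(\fe),\qquad\frac{a^\ell}{r\sqrt\rho}=\cO\Big(\frac{\nu^{\kappa/3}}{\sqrt{\nu t}}\fe\Big),\qquad\frac{Ja^\ell}{r\sqrt\rho}=\cO(\nu^\kappa).
\end{equation}
Moreover $T_X^+a^\ell=r^{-1}X\cdot\nabla(ra^\ell)$ and $T_X^-\w^\ell=rX\cdot\nabla(\w^\ell/r)$. So, for any meridional field $X$, each of
\begin{equation}\label{layerterms}
X_r\w^\ell,\quad\sqrt\rho\,T_X^+a^\ell,\quad JT_X^-\w^\ell\qquad\text{has the form}\qquad\cO\big((1+y^{-1/2})\fe\big)\frac{rX_r}{\nu t}+\cO(\fe)X_z .
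\end{equation}

\section{Inviscid limit for the irregular part}\label{sec-irr}

We treat both theorems together. In the case of Theorem \ref{weak} we put $t_0=\infty$. For $t<t_0$ no layer is used: we set $m,a^\ell,\w^\ell,b^\ell,B^h,\mathcal R$ equal to zero.

Fix $0<\tau\le\nu$, and let $u$ be the smooth axisymmetric solution of \eqref{NS} with $u(\tau)=\bar u(\tau)+v(\tau)$. Our estimates will be uniform in $\tau$, and we let $\tau\to0$ in Section \ref{sec-proof}.

\subsection{Equations for the remainder}

Let $\chi(r)$ be a smooth cutoff, equal to $1$ for $r\le20d$ and to $0$ for $r\ge21d$. We decompose
\[
u=\bar u+\big(b^I+\chi a\,e_\theta\big)+u^O,\qquad b^I=\BS(\chi\w),\qquad\Theta=\|u^O-v\|_{H^3(\RR^2\times\TT)},
\]
and denote by $b^O$ the meridional part of the regular component $u^O$. The remainder in the irregular component is
\[
w=b^I-b^\ell,\quad q=\chi a-a^\ell,\quad\varpi=\chi\w-\w^\ell,\qquad f=(w,Q,Z)=(w,\sqrt\rho\,q,J\varpi).
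\]
Both $f$ and $\Theta$ vanish at $t=\tau$, and $f$ has a jump at $t_0$. The dissipation of the mode $k$ is
\[
D_k^2=\nu\big(\|\pt_rf_k\|^2+k^2\|f_k\|^2+\|r^{-1}(w_r,Q,Z)_k\|^2\big)+t^{-1}\big\|\sqrt{1+y}\,(Q,Z)_k\big\|^2 .
\]
With $A_k=\jk k^2e^{\lambda(t)[k]}$, we set
\[
\cE=\sum A_k^2\|f_k\|^2,\qquad\cK=\sum\jk kA_k^2\|f_k\|^2,\qquad\cD=\sum A_k^2D_k^2,\qquad\cN^2=\frac L\nu\,\cD .
\]
The radius $\lambda$ is the solution of
\begin{equation}\label{radius}
\dot\lambda=-\Lambda(1+\cN^2),\qquad\lambda(\tau)=\sigma,
\end{equation}
where the constant $\Lambda$ will be fixed below. The right side is locally Lipschitz in $\lambda$, because $[k]\le1/\nu$. In this section and the next, we work on an interval $[\tau,T_1]\subset[\tau,T]$ on which $u$ is smooth and
\begin{equation}\label{H}
\cE\le\nu,\qquad\Theta\le\sqrt\nu,\qquad\lambda\ge0 .
\end{equation}
We use Proposition \ref{prop-reg} below, whose proof relies only on \eqref{H} and Section \ref{sec-app}.

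Let $B^O$ be the product of $b^O$ with a smooth radial cutoff, equal to $1$ for $r\le21d$ and to $0$ for $r\ge22d$. Put $B=b^\ell+B^O$ and $\tilde B=B-B^h$. Then $b=B+w$ on the support of $\chi$. By \eqref{vh}, \eqref{Bh}, \eqref{app3}, \eqref{sup} and Proposition \ref{prop-reg}(c),
\begin{equation}\label{coef}
B,\ b^\ell,\ \nabla B^O=\cO(1),\qquad B_r,\ b_r^\ell=\cO(r),
\end{equation}
and for $t>t_0$,
\begin{equation}\label{coef2}
\tilde B=\cO(\beta)e_z+\cO(r\beta)e_r,\qquad\beta=\Theta+\nu L^2+r^2 .
\end{equation}
Multiplying \eqref{scalar} by $\chi$ produces the errors
\[
e_1=[T_b^+-\nu\Delta_1,\chi]a,\qquad e_2=[T_b^--\nu\Delta_1,\chi]\w+\chi(1-\chi)\pt_za^2/r .
\]
On their support the weights are $O(e^{56d^2/\nu t})$, and $e^{\sigma[k]}\le e^{d^2/\nu t}$. So Proposition \ref{prop-reg}(a) gives
\begin{equation}\label{cut}
\|\sqrt\rho\,e_1\|_\sigma+\|Je_2\|_\sigma+\|\BS(e_2)\|_\sigma\lesssim\nu .
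\end{equation}
Taking the curl, one checks that the equation for $\chi\w$ is equivalent to
\[
(\pt_t-\nu\Delta)b^I+\PP\big\{\chi\w\,e_\theta\times(B+w)-(2\Omega\chi a+(\chi a)^2/r)e_r\big\}=\BS(e_2).
\]
We subtract \eqref{app1}, its curl, and \eqref{app2}. We also use $\curl w\times X=X\cdot\nabla w+\sum_jw_j\nabla X_j-\nabla(X\cdot w)$. The result is
\begin{equation}\label{system}
\begin{aligned}
(\pt_t-\nu\Delta)w-\PP(NQe_r)&=\PP F^w,\\
\sqrt\rho\,(\pt_t-\nu\Delta_1)q+Nw_r&=F^Q,\\
J(\pt_t-\nu\Delta_1)\varpi&=F^Z .
\end{aligned}
\end{equation}
Here $F=(\PP F^w,F^Q,F^Z)$ is the sum of a linear part, a quadratic part and a source:
\begin{align*}
F^w_{\rm lin}&=-B\cdot\nabla w-w\cdot\nabla b^\ell-\textstyle\sum_jw_j\nabla B_j^O+2r^{-1}a^\ell q\,e_r,\\
F^Q_{\rm lin}&=-\sqrt\rho\,(T_B^+q+T_w^+a^\ell)+(1-\chi)Nw_r,\\
F^Z_{\rm lin}&=-J(T_B^-\varpi+T_w^-\w^\ell)+2J\pt_z(\Omega q+a^\ell q/r),\\[3pt]
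F^w_{\rm quad}&=-w\cdot\nabla w+r^{-1}q^2e_r,\qquad F^Q_{\rm quad}=-\sqrt\rho\,T_w^+q,\qquad F^Z_{\rm quad}=-JT_w^-\varpi+J\pt_zq^2/r,\\[3pt]
F^w_{\rm src}&=-\w^\ell e_\theta\times\tilde B+\nu\pt_z^2m\,e_z+r^{-1}(a^\ell)^2e_r+\BS(e_2),\\
F^Q_{\rm src}&=-\sqrt\rho\,\big(\mathcal R+T^+_{\tilde B}a^\ell-\nu\pt_z^2a^\ell-e_1\big)-N\tilde B_r+(1-\chi)NB_r,\\
F^Z_{\rm src}&=-J\big(T^-_{\tilde B}\w^\ell-\nu\pt_z^2\w^\ell-\pt_z(a^\ell)^2/r-e_2\big).
\end{align*}

The goal of this section is the following estimate.

\begin{proposition}\label{prop-irr}
The constant $\Lambda$ can be chosen so that, under \eqref{H}, there is a functional $\tilde\cE$ with $\frac12\cE\le\tilde\cE\le2\cE$ and
\begin{align}
\tfrac d{dt}\tilde\cE+c\cD&\le C(1+\cN^2)\cE+C\alpha\cE^{1/2}&&(t<t_0),\label{early}\\
\tfrac d{dt}\tilde\cE+c\cD&\le C\Big(1+\cN^2+\frac1{tL}\Big)\cE+C\Big(\frac\nu L+\Theta^2\Big)&&(t>t_0).\label{late}
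\end{align}
\end{proposition}

\subsection{A smoothing estimate for the axial waves}

Let $\Psi=\int_0^yw_z\,dy$ be the axial flux of the remainder, so that $w_r=-\frac{2\nu t}r\pt_z\Psi$. By Cauchy-Schwarz,
\begin{equation}\label{flux1}
\sqrt{\nu t}\,|\Psi_k(y)|\lesssim\sqrt y\,\|w_k\| .
\end{equation}
In the layer, this loses the factor $\sqrt Y$. We therefore introduce
\[
S_k^2=\nu t\int_Y^{Y+1}|\Psi_k|^2dy\quad(t>t_0),\qquad S_k=0\quad(t<t_0),\qquad\cS=\sum|k|A_k^2S_k^2 .
\]
For $t>t_0$ we then have
\begin{equation}\label{flux2}
\sqrt{\nu t}\,|\Psi_k(y)|\lesssim S_k+\sqrt{1+|\eta|}\,\|w_k\| .
\end{equation}

\begin{lemma}\label{lem-linear}
There are real quantities $M_k$ with $|M_k|\le\frac12\|f_k\|^2$ and the following property. For any splitting $F=F^{(1)}+F^{(2)}$ in which $F^{(2)}$ has no $w$-component,
\[
\frac d{dt}\big(\|f_k\|^2-M_k\big)+c\big(D_k^2+|k|S_k^2\big)\lesssim\jk k\|f_k\|^2+\|F_k^{(1)}\|\|f_k\|+\Big\|\sqrt{\tfrac t{1+y}}\,F_k^{(2)}\Big\|^2 .
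\]
\end{lemma}

\begin{proof}
We omit the index $k$.

\emph{Energy.} Test the three equations \eqref{system} with $w$, $Q$ and $Z$. The two terms containing $N$ cancel. For $Q$ we use \eqref{agmon} with $h=\frac12\log\rho$. Since $\rho=\int_0^1e^{sy}ds$, we have $\frac14\le h'\le\frac12$, and so
\[
\pt_th+\nu|\pt_rh|^2=\frac yt(h'^2-h')\le-\frac{3y}{16t}.
\]
Together with $\nu/r^2=1/(4ty)$, this gives all the terms of $D^2$ that involve $Q$. For $Z$ we take $h=\log J$, for which
\[
\pt_th+\nu|\pt_rh|^2-\frac\nu{r^2}=\frac1t\Big(1-\frac y4\Big).
\]
This has the right sign for $y\ge8$. On the remaining region, $\mu\le\sqrt\nu\,t$ gives
\[
\frac1t\int_{y\le8}\Big(1+\frac1y\Big)|Z|^2\lesssim\frac{\mu^2}t\|\varpi\|^2\lesssim t\,\nu\|(\nabla w)_k\|^2,
\]
which is absorbed by the dissipation of $w$ when $T$ is small. This proves the lemma without $M$ and $S$. We take $M=0$ if $t<t_0$ or $k=0$, and assume from now on that $t>t_0$ and $k\ne0$.

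\emph{The multiplier.} With $K_0,K_1$ the modified Bessel functions, define
\[
\varsigma=\frac{K_0(|k|r)}{K_1(|k|r)},\qquad\fm=\mathcal Tw:=w_z+i\sgn(k)\,\varsigma\,w_r,\qquad g=rK_1(|k|r).
\]
Recall that $0<\varsigma<1$, that $|r\pt_r\varsigma|\le C$, and that $g$ is decreasing. The relations $K_0'=-K_1$, $(xK_1)'=-xK_0$ and $\nabla\cdot w=0$ give $\pt_r(g\fm)=-g\varpi$. Applying this identity to $\PP(NQe_r)$, whose curl is $ikNQ$, we obtain
\begin{equation}\label{ukai}
\pt_t\fm=\nu\mathcal T\Delta w+\mathcal T\PP F^w+\frac{ik}g\int_r^\infty gNQ\,dr .
\end{equation}
The point is that the last term does not involve smaller radii, where $N$ is large. Next let
\[
\zeta=\frac r{2\nu tN}=\frac t{Y^2}\,\frac y{\sqrt{1-e^{-y}}}\,e^{\eta/2}.
\]
Let $\phi(\eta)$ be smooth and nonincreasing, equal to $1$ for $\eta\le-1$ and to $0$ for $\eta\ge2$, with $\phi'<0$ on $[0,1]$. We define
\[
M=\sgn(k)\operatorname{Im}\int_{\RR^2}\phi\,\zeta\,Q\,\overline\fm .
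\]
From the formula for $\zeta$, with $\pt_t$ at fixed $r$,
\begin{equation}\label{zeta}
\phi\zeta\lesssim\frac tY\min(1,\sqrt y)\mathbf 1_{\eta\le2},\qquad|r\pt_r(\phi\zeta)|+|t\pt_t(\phi\zeta)|\lesssim(1+y)\frac tY\min(1,\sqrt y)\mathbf 1_{\eta\le2}.
\end{equation}
In particular $|M|\le\frac12\|f\|^2$. We now compute $\dot M$.

\emph{The wave terms.} We have $-\zeta Nw_r=ik\Psi$ and $\fm=\Psi'+\frac{2\nu t|k|\varsigma}r\Psi$. As $\Psi(0)=0$, the term $-Nw_r$ in $\pt_tQ$ contributes
\[
|k|\operatorname{Re}\int_{\RR^2}\phi\Psi\overline\fm=4\pi\nu t|k|\int_0^\infty\Big(-\frac{\phi'}2+\frac{2\nu t|k|\varsigma}r\phi\Big)|\Psi|^2dy\ \ge\ c|k|S^2 .
\]
Since $N\,dr=dy/\zeta$, the last term of \eqref{ukai} contributes at most
\[
4\pi\nu t|k|\iint_{y<y_1}\frac{\zeta(y)}{\zeta(y_1)}|Q(y)||Q(y_1)|\,dy_1\,dy\le2|k|\|Q\|^2 .
\]
Here we used that $y/\sqrt{1-e^{-y}}$ is increasing, so that $\zeta(y)/\zeta(y_1)\le e^{-(y_1-y)/2}$.

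\emph{The other terms.} For a scalar $\psi$, write
\[
\hat D(\psi)=\sqrt\nu\big(\|\pt_r\psi\|+|k|\|\psi\|+\|\psi/r\|\big)+\big\|\sqrt{(1+y)/t}\,\psi\big\| .
\]
By \eqref{zeta} and $\sqrt\nu/r=1/(2\sqrt{ty})$,
\[
\hat D(\phi\zeta Q)\lesssim\frac tYD,\qquad\hat D(\phi\zeta\fm)\lesssim\frac tYD+\|w\| .
\]
The diffusion and the time derivative of the weight in the equation for $Q$ contribute $O(D\hat D(\phi\zeta\fm))$, after one integration by parts. Likewise $\nu\mathcal T\Delta w$ contributes $O(D\hat D(\phi\zeta Q))$. The derivative $\pt_t(\phi\zeta)$ contributes $O(D\|w\|)$. The forces contribute at most
\[
C\|F^{(1)}\|\|f\|+C\big\|\sqrt{t/(1+y)}\,F^{(2)}\big\|\|w\| .
\]
Altogether, $\dot M-c|k|S^2$ is bounded below by $-C(|k|\|f\|^2+Y^{-1}D^2+D\|f\|)$ minus these force terms. Subtracting from the energy inequality proves the lemma, since $Y$ is large.
\end{proof}

\subsection{Estimates for the remainder}

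If $e^h$ is either of the weights $\sqrt\rho$ and $J$, then
\begin{equation}\label{conj}
e^hT_X^\pm(e^{-h}g)=X\cdot\nabla g+X_r\Big(\pm\frac1r-\pt_rh\Big)g,\qquad|\pt_rh|\le\frac1r+\frac r{4\nu t}.
\end{equation}

\begin{lemma}[Linear terms]\label{lem-lin}
There is a splitting of $F_{\rm lin}$ such that
\[
\sum A_k^2\|F^{(1)}_k\|\|f_k\|\lesssim\cK+\sqrt{\cS\cK}+\Big(1+\frac{\mathbf 1_{t>t_0}}{tL}\Big)^{1/2}\sqrt{\cD\cE},\qquad\Big\|\sqrt{\tfrac t{1+y}}\,F^{(2)}\Big\|_\lambda^2\lesssim t^2\cD .
\]
\end{lemma}

\begin{proof}
By Young's convolution inequality in $k$, a coefficient $\cO(\phi)$ may be replaced by $\phi$ in all these sums. In particular, a coefficient $\cO(1)$ times $f$ or $\pt_zf$ contributes $O(\cK)$. We call such terms harmless.

In \eqref{conj} with $X=B$ and $g=Q$ or $Z$, the terms $B_z\pt_zg$ and $B_rg/r$ are harmless by \eqref{coef}. The others have size $r|\pt_rg|+y|g|$. We put them in $F^{(2)}$, and they satisfy the second bound. Everything else goes into $F^{(1)}$.

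The terms $B_z\pt_zw$, $w_j\nabla B^O_j$ and $(1-\chi)Nw_r$ are harmless. So is $J\pt_z(\Omega q+a^\ell q/r)$, by $J\Omega/\sqrt\rho\le\frac14$ and \eqref{sizes}. The same bound holds for $\PP(a^\ell qe_r/r)$, by \eqref{sup} and \eqref{sizes}. For a divergence-free meridional field $X$ with curl $\w^Xe_\theta$, we have
\[
\pt_rX_r=-\pt_zX_z-X_r/r,\qquad\pt_rX_z=\pt_zX_r-\w^X .
\]
Applied to $X=b^\ell$ and $X=w$, this shows that $w\cdot\nabla b^\ell$ and $B_r\pt_rw$ are harmless, except for $w_r\w^\ell$ and $B_r\varpi$.

The terms $w_r\w^\ell$, $\sqrt\rho\,T_w^+a^\ell$ and $JT_w^-\w^\ell$ are described by \eqref{layerterms}, with $rw_r/\nu t=-2\pt_z\Psi$. Using \eqref{flux1} for $y\le1$ and \eqref{flux2} for $y\ge1$, we get
\[
\|(1+y^{-1/2})\fe\,\Psi_k\|\lesssim S_k+\|w_k\| .
\]
These three terms thus contribute $O(\cK+\sqrt{\cS\cK})$.

It remains to bound $B_r\varpi$. Let $\mathcal X=\{r\ge\sqrt\nu\}$ for $t<t_0$, and $\mathcal X=\{\eta\ge\sqrt Y\}$ for $t>t_0$. By \eqref{Bh}, \eqref{coef} and \eqref{coef2}, we have $B_r=\cO(\sqrt\nu+r\mathbf 1_{\mathcal X})$. Now $\sqrt\nu\|\varpi_k\|\lesssim D_k$. Also $r\varpi=2\sqrt{\nu t}\,\mu^{-1}e^{-y/2}Z$ and $\|Z_k\|\le\sqrt tD_k$, so that
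\[
\|r\mathbf 1_{\mathcal X}\varpi_k\|\le2\max\Big(\frac\alpha{\sqrt\nu},1\Big)\sup_{\mathcal X}e^{-y/2}\;D_k .
\]
The factor in front of $D_k$ is at most $2$ if $\alpha\le\sqrt\nu$. Otherwise, for $t<t_0$, it is at most $2\nu^{-1/2}e^{-1/8t_0}\lesssim1$. For $t>t_0$, it equals $4Y^2e^{-\sqrt Y/2}t^{-1/2}\lesssim(tL)^{-1/2}$, by \eqref{Ybounds}.
\end{proof}

\begin{lemma}[Quadratic terms]\label{lem-quad}
There holds
\[
\sum A_k^2\|F_{{\rm quad},k}\|\|f_k\|\lesssim\cN\cK+\cE^{1/2}(\cD+\cE).
\]
\end{lemma}

\begin{proof}
Consider the interaction of two modes $l$ and $j$ with $l+j=k$. By \eqref{conj} and \eqref{sup}, the terms containing $w_{r,l}$ are bounded by $C|l|\|w_l\|\nu^{-1/2}D_j$. In $\PP(q^2e_r/r)$ we use \eqref{sup} and put the factor $1/r$ on the lower frequency. The remaining terms are $w_z\pt_zf$ and $J\pt_zq^2/r$. Since $J/(r\rho)\lesssim\mu/\sqrt{\nu t}\le1$, they are bounded by $C(|l|+|j|)\||f_l||f_j|\|$. To this we apply \eqref{product}, with $g$ the lower frequency. Altogether,
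\[
\|F_{{\rm quad},k}\|\lesssim\sum_{l+j=k,\ |l|\le|j|}\Big(\jk j\sqrt{\tfrac L\nu}\,D_l\|f_j\|+\jk j\sqrt\nu\,\|f_l\|D_j+\frac{\jk l}{\sqrt\nu}\|f_l\|D_j\Big).
\]
In this sum, $A_k\lesssim e^{\lambda[l]}A_j$ and $\jk j\lesssim\jk k\jk l$. Also $\sum\jk le^{\lambda[l]}x_l\lesssim(\sum A_l^2x_l^2)^{1/2}$. The three terms therefore contribute $\cN\cK$, $\cE^{1/2}(\cD+\cE)$ and $\cN\cE$.
\end{proof}

\begin{lemma}[Source]\label{lem-src}
For $t<t_0$, $\|F_{\rm src}\|_\sigma\lesssim\alpha$. For $t>t_0$, there is a splitting of $F_{\rm src}$ such that
\[
\|F^{(1)}\|_\sigma\lesssim\Theta+\nu^{1/2+\kappa/3},\qquad\Big\|\sqrt{\tfrac t{1+y}}\,F^{(2)}\Big\|^2_\sigma\lesssim\frac\nu L .
\]
\end{lemma}

\begin{proof}
The terms in \eqref{cut} and $(1-\chi)NB_r$ have norm $O(\nu)$. Moreover $\|Nr\|\lesssim\alpha$ and $\|Nr^3\|\lesssim\alpha\nu$. This settles the case $t<t_0$, since $B_r=\cO(r)$ and $\alpha\ge\nu$.

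For $t>t_0$, take $F^{(2)}=(0,-\sqrt\rho\,\mathcal R,0)$. By \eqref{sizes}, its contribution is at most $C\nu\int\fe^2(1+y)^{-1}dy\lesssim\nu/Y$. By \eqref{coef2}, $\|N\tilde B_r\|_\sigma\lesssim\Theta+\nu L^2$. The three terms \eqref{layerterms} with $X=\tilde B$ are $\cO((1+y)\beta\fe)$, so their norm is $O(\sqrt\nu L(\Theta+\nu L^2))$. The same bound holds for $\PP(\w^\ell\tilde B_ze_r)$, by \eqref{sup} and $\w^\ell=\cO(r\fe/\nu t)$. The terms with $\nu\pt_z^2$ have norm $O(\nu)$. Finally, by \eqref{sizes} and \eqref{sup}, the two terms with $(a^\ell)^2$ have norm $O(\nu^{\kappa/3}\sqrt\nu)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-irr}]
Let $\tilde\cE=\sum A_k^2(\|f_k\|^2-M_k)$. We sum the inequalities of Lemma \ref{lem-linear} and insert Lemmas \ref{lem-lin}--\ref{lem-src}. The terms $t^2\cD$ and $\cE^{1/2}\cD$ are absorbed for small $T$ and $\nu$. The terms $\sqrt{\cS\cK}$ and $\sqrt{\cD\cE}$ are handled by Young's inequality. We obtain
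\[
\frac d{dt}\tilde\cE+c\cD+|\dot\lambda|\sum[k]A_k^2\|f_k\|^2\le C(1+\cN)\cK+\text{the right side of \eqref{early} or \eqref{late}},
\]
with constants independent of $\Lambda$. Treating $|k|\le1/\nu$ and $|k|>1/\nu$ separately, we have for every $\varepsilon>0$
\[
(1+\cN)\jk k\le\varepsilon\nu k^2+C_\varepsilon(1+\cN^2)([k]+1).
\]
For small $\varepsilon$ the first term is absorbed by $\cD$. By \eqref{radius}, the term with $[k]$ is absorbed once $\Lambda$ is large.
\end{proof}

\section{Inviscid limit for the regular part}\label{sec-reg}

We now show that the two components are separated by a region where the vorticity is exponentially small, and we compare $u^O$ with $v$.

\begin{proposition}\label{prop-reg}
Assume \eqref{H}. If $T$ is small, the following hold on $[\tau,T_1]$.
\begin{itemize}
\item[(a)] For $18d\le r\le25d$ and all $j$, $\ |\nabla^ja|+|\nabla^j\w|\le C_je^{-60d^2/\nu t}$ and $|\nabla^jb|\le C_j\nu^{-C_j}$.
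\item[(b)] $\Theta(t)\lesssim\int_\tau^t(\cE^{1/2}+\nu L^2)\,ds$.
\item[(c)] For $r\le22d$, the field $b^O-v$ and its gradient are $\cO(\Theta+\nu)$.
\end{itemize}
\end{proposition}

\subsection{The region between the two components}

\begin{proof}[Proof of (a)]
Let $\Gamma=ru_\theta$ and $\xi=\w/r$. They solve
\begin{equation}\label{Gxi}
\Big(\pt_t+b\cdot\nabla-\nu\Delta+\frac{2\nu}r\pt_r\Big)\Gamma=0,\qquad\Big(\pt_t+b\cdot\nabla-\nu\Delta-\frac{2\nu}r\pt_r\Big)\xi=\frac{\pt_z\Gamma^2}{r^4}.
\end{equation}
By the maximum principle, $|\Gamma|\le C$. We claim that $b=b^\ell+b^O+w$ is bounded on $r\ge d/2$. This is clear for $b^\ell$ and $b^O$, and for $w_r$ by \eqref{sup}. For $w_z$ we use
\begin{equation}\label{wz}
r|w_{z,k}(r)|^2\le2\int_r^\infty|w_{z,k}||\pt_rw_{z,k}|\,r\,dr
\end{equation}
and $\pt_rw_z=\pt_zw_r-\varpi$, noting that $J\ge1$ on $r\ge d/2$. For the same reason, $\w$ is bounded in $L^2(r\ge d/2)$.

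In the variables $(t/\nu,x/\nu)$, the equations \eqref{Gxi} have unit viscosity and a bounded drift on $r\ge d/2$. We alternate local parabolic estimates for \eqref{Gxi} with interior div-curl estimates for $b$, as in Serrin's regularity theorem \cite{Se}. This gives
\begin{equation}\label{poly}
|\nabla^ju|\le C_j\nu^{-C_j}\qquad\text{on }\ \mathcal A=\{d\le r\le44d\}.
\end{equation}
The bound holds up to $t=\tau$, since all derivatives of the data are bounded on $r\ge d/2$.

Let $C_1$ bound the radial drifts of both equations \eqref{Gxi} on $\mathcal A$, and assume $C_1T\le d/2$. For $0<\vartheta\le1$, a direct computation shows that
\[
H_\vartheta=\exp\Big(-\vartheta\frac{(r-d-C_1t)_+^2}{4\nu t}\Big)+\exp\Big(-\vartheta\frac{(44d-r-C_1t)_+^2}{4\nu t}\Big)
\]
is a supersolution for both operators on $\mathcal A$. Also $H_\vartheta\ge1$ on $\pt\mathcal A$. At $t=\tau$ we have $\Gamma-\alpha=-\alpha e^{-y}$ and $\xi=0$ on $\mathcal A$. Hence $|\Gamma-\alpha|\le CH_1$. Interpolating in $z$ with \eqref{poly}, we get $|\pt_z\Gamma|\le\nu^{-C}H_{0.95}$. Comparison with a multiple of $(1+t)H_{0.95}$ then gives $|\xi|\le\nu^{-C}H_{0.95}$.

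For $18d\le r\le25d$, we have $H_{0.95}\le2e^{-64d^2/\nu t}$ and $e^{-y}\le e^{-81d^2/\nu t}$. One more interpolation with \eqref{poly} proves (a).
\end{proof}

\subsection{Apriori estimates for the remainder}

\begin{proof}[Proof of (b) and (c)]
On $r\ge18d$, the curl of $b^I$ is bounded with all its derivatives by (a). By interior elliptic estimates and \eqref{app3},
\begin{equation}\label{bI}
\|b^I\|_{H^6(r\ge19d)}\lesssim\|b^I\|_{L^2(r\ge18d)}+\nu\lesssim\cE^{1/2}+\nu L^2 .
\end{equation}
Let $H$ be the product of $\bar u+b^I$ with a radial cutoff, equal to $0$ for $r\le19d$ and to $1$ for $r\ge20d$. It is bounded in $W^{4,\infty}$. Multiplying \eqref{scalar} by $1-\chi$ and returning to the velocity, we find
\[
\pt_tu^O+u^O\cdot\nabla u^O+\curl u^O\times H+\nabla p=\nu\Delta u^O+e .
\]
Here $e$ consists of cutoff errors supported in $20d\le r\le21d$, or their images under $\BS$, and of the terms $(1-\chi)\bar\w b_r$ and $(1-\chi)\bar\w a$. By (a) and \eqref{bI}, $\|e\|_{H^3}\lesssim\nu$. The difference $\delta=u^O-v$ therefore solves
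\[
\pt_t\delta+(u^O+H)\cdot\nabla\delta+\delta\cdot\nabla v+\sum_j\delta_j\nabla H_j+\nabla p-\nu\Delta\delta=\curl v\times\Big(\frac\alpha re_\theta-H\Big)+\nu\Delta v+e .
\]
By \eqref{bI}, the right side is $O(\cE^{1/2}+\nu L^2)$ in $H^3$. Since $u^O$ is bounded in $H^3$, the usual energy estimate gives $\dot\Theta\lesssim\Theta+\cE^{1/2}+\nu L^2$. This proves (b).

For (c), we split the azimuthal vorticity of $\delta$ by a smooth cutoff between $24d$ and $25d$. By (a), the velocity of the inner piece is $O(e^{-60d^2/\nu t})$ in every Sobolev space. Since $e^{\sigma[k]}\le e^{d^2/\nu t}$, this velocity and its gradient are $\cO(\nu)$. The velocity of the outer piece is $O(\Theta+\nu)$ in $L^2$, and it is irrotational for $r<24d$. There its $k$-th mode is a multiple of $I_0(kr)e_z-iI_1(kr)e_r$. On $r\le22d$, this mode and its gradient are thus bounded by $C\jk k^2e^{-d|k|}(\Theta+\nu)$.
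\end{proof}

\section{Proof of inviscid limit}\label{sec-proof}

\begin{proposition}\label{prop-boot}
There is $T>0$ such that, for $\nu$ small and every $0<\tau\le\nu$, the solution $u$ exists on $[\tau,T]$, satisfies \eqref{H}, and
\begin{equation}\label{final}
\cE(t)+\int_\tau^t\cD\,ds\lesssim\begin{cases}\alpha^2t^2,&t<t_0,\\ \nu\,(t/L+\nu^\kappa),&t>t_0.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
Let $\varepsilon_0=\min(1,\sigma/4\Lambda)$ and $T\le\varepsilon_0$. Consider the maximal interval in $[\tau,T]$ on which $u$ is smooth and
\[
\cE\le\nu,\qquad\Theta\le\sqrt\nu,\qquad\int_\tau^t\cN^2ds\le\varepsilon_0 .
\]
There $\lambda\ge\sigma/2$, so \eqref{H} holds. The first bound in \eqref{final} follows from \eqref{early} and Gronwall's lemma.

At $t_0$, the jump of $f$ is $O(\sqrt{\nu t_0L})$ in $\|\cdot\|_\sigma$, by \eqref{Bh} and \eqref{sizes}. Since $\alpha^2t_0^2=\nu^{1+\kappa}$, we have $\cE(t_0^+)\lesssim\nu^{1+\kappa}$. Next, $\int_{t_0}^T(tL)^{-1}dt\le1$, and Proposition \ref{prop-reg}(b) gives $\Theta^2\lesssim\int_\tau^t\cE\,ds+\nu^2L^4$. The second bound in \eqref{final} thus follows from \eqref{late} and Gronwall's lemma.

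In both ranges of $\alpha$, we conclude that
\[
\cE+\Theta^2\lesssim\frac\nu L,\qquad\int_\tau^t\cN^2ds\lesssim T+L\nu^\kappa .
\]
For $T$ and then $\nu$ small, this improves the three assumptions. By Ladyzhenskaya's inequality, $\|(w,q)\|_{L^\infty_zL^4}^4\lesssim\cE\cD/\nu$. Hence $u-\bar u$ is bounded in the three spaces that define strong solutions, uniformly in $\tau$. By Lemma \ref{lem-unique}, $u$ cannot cease to be smooth, and the interval is $[\tau,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Denote by $u_\tau$ the solution just constructed. For $\tau'<\tau\le\nu$, Propositions \ref{prop-boot} and \ref{prop-reg}(b) give $\|u_{\tau'}(\tau)-u_\tau(\tau)\|_{L^2}\lesssim\tau$. Extend $u_\tau-\bar u$ by $v$ on $[0,\tau]$. By Lemma \ref{lem-unique}, this family is Cauchy in $C([0,T];L^2)$ as $\tau\to0$, for fixed $\nu$. Its limit gives a strong solution with data \eqref{data}. The same lemma gives uniqueness and smoothness. By lower semicontinuity, it suffices to prove the estimates for $u=u_\tau$.

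We have
\[
u-\bar u-v-me_z=w+(b^\ell-me_z)+(q+a^\ell)e_\theta+(u^O-v).
\]
Each term is $O(\sqrt\nu)$ in $L^\infty_zL^2(\RR^2)$, by \eqref{H}, \eqref{app3} and \eqref{sizes}. For $t>t_0$, \eqref{main1} now follows from the first bound in \eqref{Bh}. For $t<t_0$ it follows as well, since then $R^2\le4\nu t_0L\lesssim\nu$.

On $r\le d$ we have $e_z\cdot\curl u-\bar\w=(\pt_r+r^{-1})(q+a^\ell)$. By Cauchy-Schwarz,
\[
\|(\pt_r+r^{-1})q_k\|_{L^1}\lesssim\|\rho^{-1/2}\|\,\nu^{-1/2}D_k\lesssim\sqrt t\,D_k .
\]
So $q$ contributes $O(\int\cD\,dt)=O(\nu/L)$ to \eqref{main2}. By \eqref{app2}, $(\pt_r+r^{-1})a^\ell$ has $L^1$ norm $O(\nu Y^3/\alpha)=O(\nu^{1/2+\kappa}L^3)$, and $\int_{t_0}^Tdt/t\le L$. This proves \eqref{main2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
Existence, uniqueness and the first estimate are obtained as above, with no layer. By \eqref{local},
\[
\Big(\pt_t+v^h\cdot\nabla-\nu\pt_r^2+\frac\nu r\pt_r\Big)\Gamma^*=0 .
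\]
Hence $\Gamma-\Gamma^*$ solves the first equation in \eqref{Gxi} with the source $(v^h-b)\cdot\nabla\Gamma^*+\nu\pt_z^2\Gamma^*$. On $r\le20d$, \eqref{vh} and Proposition \ref{prop-reg}(c) give
\[
b-v^h=w+\cO(\beta)e_z+\cO(r\beta)e_r ,
\]
with $\beta$ as in \eqref{coef2}. For small $T$,
\[
|\pt_r\Gamma^*|\lesssim\frac\alpha{\sqrt{\nu t}}e^{-y/2},\qquad|\pt_z\Gamma^*|+|\pt_z^2\Gamma^*|\lesssim\alpha t\,y\,e^{-y/2}.
\]
By \eqref{sup} and \eqref{wz}, $|w_r|\lesssim\cE^{1/2}$ and $y^{1/4}|w_z|\lesssim\nu^{-1/2}t^{-1/4}(\cE\cD)^{1/4}$. Using \eqref{final}, $\Theta\le\sqrt\nu$ and $\alpha\ge\nu$, we find that the source is $O(\alpha^2/\sqrt\nu)$ in $L^1_tL^\infty(r\le20d)$.

The difference $\Gamma-\Gamma^*$ vanishes on the axis. It is $O(\alpha\tau)$ at $t=\tau$, and exponentially small at $r=20d$ by Proposition \ref{prop-reg}(a). The maximum principle gives $|\Gamma-\Gamma^*|\lesssim\alpha^2/\sqrt\nu\le\nu^\kappa\alpha$.
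\end{proof}

\appendix
\section{Appendix}

We gather here three auxiliary results.

\begin{lemma}
For a divergence-free meridional field $w$ and an axisymmetric function $g$,
\begin{equation}\label{sup}
\|w_{r,k}\|_{L^\infty}\le|k|\|w_k\|,\qquad\|(\PP(ge_r))_k\|\le|k|\|g_k\|_{L^1(\RR^2)} .
\end{equation}
For $g,h\in H^1(\RR^2)$,
\begin{equation}\label{product}
\|gh\|\lesssim\sqrt L\,\|\nabla g\|\|h\|+\nu\|g\|\|\nabla h\| .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from $w_{r,k}=-\frac{ik}r\int_0^rw_{z,k}\,r\,dr$ and Cauchy-Schwarz. The second is its dual. For $p\ge4$, the Gagliardo-Nirenberg inequalities give
\[
\|gh\|\le\|g\|_{L^p}\|h\|_{L^{2p/(p-2)}}\lesssim\sqrt p\,\big(\|\nabla g\|\|h\|\big)^{1-2/p}\big(\|g\|\|\nabla h\|\big)^{2/p}.
\]
Take $p=L$, so that $\nu^{-4/p}=e^4$. The right side is then at most $e^4\sqrt L\,(\|\nabla g\|\|h\|+\nu^2\|g\|\|\nabla h\|)$.
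\end{proof}

\begin{lemma}
Let $h=h(t,r)$ and $G=e^hg$. Then, for each Fourier mode,
\begin{equation}\label{agmon}
\begin{aligned}
\operatorname{Re}\int_{\RR^2}e^h\,\overline G\,(\pt_t-\nu\Delta_1)g=\frac12\frac d{dt}\|G\|^2&+\nu\big(\|\pt_rG\|^2+k^2\|G\|^2+\|G/r\|^2\big)\\&-\int_{\RR^2}\big(\pt_th+\nu|\pt_rh|^2\big)|G|^2 .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Integrate by parts, and use $\operatorname{Re}\big(\pt_r(e^{-h}G)\,\pt_r(e^h\overline G)\big)=|\pt_rG|^2-|\pt_rh|^2|G|^2$.
\end{proof}

\begin{lemma}\label{lem-unique}
Let $u_1,u_2$ be strong solutions on $[t_1,T]$, with $t_1\ge0$. Then
\[
\sup_{t_1\le t\le T}\|u_1-u_2\|_{L^2}\le C\|(u_1-u_2)(t_1)\|_{L^2},
\]
where $C$ depends only on $\nu$ and on the norms of $u_i-\bar u$ in $L^4_tL^\infty_zL^4$. Strong solutions are smooth for $t>t_1$. A smooth solution starting at a positive time continues as long as this norm is finite.
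\end{lemma}

\begin{proof}
Write $\tilde u_i=u_i-\bar u$ and $\delta=u_1-u_2=b+qe_\theta$, with $b$ meridional. Then
\[
\pt_t\delta-\nu\Delta\delta+\nabla p-2\Omega q\,e_r+\bar\w b_r\,e_\theta+\tilde u_1\cdot\nabla\delta+\delta\cdot\nabla\tilde u_2=0 .
\]
Let $\rho_*=\min(\rho,16\nu^{-2})$ and $Q=\sqrt{\rho_*}\,q$. We test with the divergence-free field $b+\rho_*qe_\theta$. For $h=\frac12\log\rho_*$ we have $0\le h'\le\frac12$, so that $\pt_th+\nu|\pt_rh|^2\le0$ in \eqref{agmon}.

The coupling term is $\int(2\Omega-\rho_*\bar\w)qb_r$. Its coefficient vanishes where $\rho_*=\rho$ and lies in $[0,2/r^2]$ elsewhere. It is thus at most $\frac\nu2\|Q/r\|_{L^2}\|b_r/r\|_{L^2}$, and it is absorbed by the dissipation.

Since $r|\pt_r\rho_*|\le C_\nu$, the gradient of the test field is bounded by $C_\nu\|\nabla\hat\delta\|_{L^2}$, where $\hat\delta=b+Qe_\theta$. Integrating by parts and applying Ladyzhenskaya's inequality in $\RR^2$, we bound the nonlinear terms by
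\[
C_\nu\sum_i\|\tilde u_i\|_{L^\infty_zL^4}\|\hat\delta\|_{L^2}^{1/2}\|\nabla\hat\delta\|_{L^2}^{3/2}.
\]
Gronwall's lemma gives the stability estimate.

For positive times, $\bar u$ is bounded with all its derivatives, so the equation for $\tilde u=u-\bar u$ is locally well posed in $H^1$ and is smoothing. The bound
\[
\|\tilde u\cdot\nabla\tilde u\|_{L^2}\lesssim\|\tilde u\|_{L^\infty_zL^4}\|\nabla\tilde u\|_{L^2}^{1/2}\|\nabla^2\tilde u\|_{L^2}^{1/2}
\]
closes the $H^1$ estimate, which is the continuation criterion. Smoothness follows by restarting from times at which $\tilde u\in H^1$ and using uniqueness.
\end{proof}

\end{document}
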